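\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}
\newcommand{\qed}{\unskip\nobreak\quad$\Box$\par\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Edge-disjoint rainbow matchings and minimum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gy\'arf\'as and S\'ark\"ozy proved that a properly edge-colored graph with minimum degree $\delta$ and at least $4\delta-3$ vertices has a rainbow matching of size $\delta$. Lo lowered the bound to $7\delta/2+2$. We show that for an absolute constant $C_0$, every such graph with $n\ge 2\delta+C_0$ vertices has $\lfloor (n-\delta)/2\rfloor+1$ pairwise edge-disjoint rainbow matchings of size $\delta$. The number of matchings is best possible for all $n$ and $\delta$, even if the colors are ignored. The bound on $n$ is best possible up to the value of $C_0$.
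\end{abstract}

\section{Introduction - Disjoint rainbow matchings in proper colorings}

An edge coloring of a simple graph is {\em proper} if its color classes are matchings, and a matching is {\em rainbow} if it repeats no color. The first half of the following problem goes back to Wang \cite{W}.

\begin{problem}\label{prob}
How many vertices force a rainbow matching of size $\delta$ in a properly colored graph of minimum degree $\delta$? How many edge-disjoint matchings of this kind are then forced?
\end{problem}

Diemunsch et al.\ \cite{D} showed that $98\delta/23$ vertices suffice for one matching, and Gy\'arf\'as and S\'ark\"ozy \cite{GS} improved this to $4\delta-3$. They also found a rainbow matching of size $\delta-2\delta^{2/3}$ when there are $2\delta$ vertices. The best published bound we know of is $7\delta/2+2$, due to Lo \cite{L}; see also Lo and Tan \cite{LT}. These two papers allow improper colorings and use the minimum color degree. We answer the second half of Problem \ref{prob} exactly, in the whole range $n\ge2\delta$ apart from an additive constant.

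\begin{theorem}\label{main}
There is an absolute constant $C_0$ such that for all $\delta\ge1$ and $n\ge 2\delta+C_0$, every properly colored graph with $n$ vertices and minimum degree at least $\delta$ contains
$$\left\lfloor \frac{n-\delta}{2}\right\rfloor+1$$
pairwise edge-disjoint rainbow matchings of size $\delta$.
\end{theorem}

The number of matchings cannot be increased. Cover $n-\delta+1$ vertices by $\lfloor (n-\delta)/2\rfloor+1$ edges, and join $\delta-1$ new vertices to all of them. The minimum degree is $\delta$, and every matching of size $\delta$ uses one of the covering edges.

We must also have $C_0\ge3$. Take two disjoint complete graphs on $\mathbb F_2^k$, $k\ge2$, and color $uv$ by $u+v$, as in \cite{MM}. Here $n=2\delta+2$. A rainbow matching of size $\delta$ would use every color and miss two vertices of one copy, and summing the colors shows that these two vertices are equal. The case $k=2$ appears in \cite{GS}.

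For $K_{n,n}$, Theorem \ref{main} says that a Latin square of order $n$ has more than $n/2$ disjoint partial transversals of size $n-O(1)$. For a single partial transversal, Keevash, Pokrovskiy, Sudakov and Yepremyan \cite{KPSY} obtained $n-O(\log n/\log\log n)$, and Montgomery \cite{M} obtained $n-1$ for large $n$. Montgomery, Pokrovskiy and Sudakov \cite{MPS} found $(1-\eps)n$ disjoint perfect rainbow matchings in $K_{n,n}$ when at most $(1-\eps)n$ colors have more than $(1-\eps)n$ edges. We do not use these results.

The proof has three parts. We find a well-behaved {\em core} in the graph, cover what lies outside it by small matchings, and complete these inside the core by the nibble and absorption \cite{RRS}. Small matchings are used in a similar way in \cite{KPSY}. The constant loss comes from the following idea, easiest to describe for the addition table of a group. We store the sum of the uncovered elements as a subset of a list of $O(\log n)$ random elements. The list is cut into a bounded number of blocks, each with only $n^\eps$ subsets, so a gadget can be prepared for every subset of every block. Each block is then cancelled by a short sum from the next list.

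Several ingredients here are borrowed. Random subset sums go back to Erd\H os and R\'enyi \cite{ER}, and the gadgets are selected by dependent random choice \cite{FS}. Absorbing templates are due to Montgomery \cite{M2}, and switching networks serve a related purpose in \cite{BMMP,MP}. Carrying a sum in a bounded set of uncovered vertices resembles the addition structure of \cite{M}.

Our proof gives no explicit value of $C_0$, and we have not been able to settle the following.

\begin{problem}
Does Theorem \ref{main} hold with $C_0=3$, at least for large $\delta$?
\end{problem}

\section{Proofs}

\subsection{Tools and main lemmas}

Besides standard concentration inequalities we use four known results.
\begin{itemize}
\item[(T1)] (Hajnal and Szemer\'edi \cite{HS}) A graph of maximum degree less than $m$ splits into $m$ independent sets whose sizes differ by at most one.
\item[(T2)] (Kahn \cite{K}) A $4$-uniform hypergraph with degrees at most $D$ and codegrees $o(D)$ splits into $(1+o(1))D$ matchings.
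\item[(T3)] (Delcourt and Postle \cite{DP}, as stated in \cite[Section 2.2]{DP2}) There is $\alpha>0$ such that the following holds for large $D$. Let $\mathcal G_1,\mathcal G_2$ be edge-disjoint $4$-uniform multihypergraphs whose union has codegrees at most $D^{2/3}$, and let $\mathcal A=V(\mathcal G_1)\cap V(\mathcal G_2)$. Suppose that each edge of $\mathcal G_2$ has exactly one vertex in $\mathcal A$, and that all degrees in $\mathcal G_1$, and all degrees in $\mathcal G_2$ outside $\mathcal A$, are at most $D$. If each vertex of $\mathcal A$ has degree at least $D-D^{2/3}$ in $\mathcal G_1$ and at least $D^{1-\alpha}$ in $\mathcal G_2$, then the union has a matching covering $\mathcal A$.
\item[(T4)] (Pippenger \cite{P}) For every $s$ there is a {\em superconcentrator} with $O(s)$ vertices and bounded degrees. This is an acyclic digraph with $s$ sources (inputs) and $s$ sinks (outputs) in which any $r$ inputs can be joined to any $r$ outputs by $r$ disjoint paths.
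\end{itemize}

Assume that Theorem \ref{main} is false. Then there is a sequence of counterexamples $G=(V,E)$ with $C:=n-2\delta\to\infty$. Adding a vertex joined to all others in new colors, and raising $\delta$ by one, gives a counterexample with the same $n-\delta$ and with $C$ one smaller. So we may assume $C=o(n)$. After deleting edges we may also assume that
\begin{equation}\label{min}
\mbox{every edge has an end of degree exactly $\delta$.}
\end{equation}
Put $m=\lfloor (n-\delta)/2\rfloor+1=n/4+o(n)$. Asymptotic notation refers to this sequence, and we pass to subsequences freely. Constants may depend on the sequence, but all estimates are uniform over vertices, colors and matchings. We write $\eta$ for a small positive constant that may be decreased as we go. {\em Almost all} means all but $o(n)$.

Vertices and colors are called {\em elements}. Thus an edge contains three elements, and two elements lie in at most one edge. For a nonnegative weighting $x$ of the edges, the {\em load} $x(q)$ of an element $q$ is the total weight of the edges containing it. A {\em packing} is a list of $m$ edge-disjoint rainbow matchings. We often use the following greedy step.
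\begin{itemize}
\item[(G)] Suppose the matchings of a packing have $o(n)$ edges each, and $E_q$ is a set of edges containing $q$. While $\Omega(n)$ edges of $E_q$ are unused, one of them can be added to any matching that misses $q$, avoiding any $o(n)$ other elements. If $|E_q|\ge m+\Omega(n)$, then $q$ can be added to all matchings in this way.
\end{itemize}

A {\em core} is a subgraph $H$ on almost all vertices, with a set $K$ of {\em tight} colors and a weighting $x:E(H)\to[\eta/n,(4-\eta)/n]$. The other colors are {\em free}. Vertices of $H$ and tight colors must have load $1+o(1)$, free colors must have load at most $1-\eta$, and one of the following must hold.
\begin{itemize}
\item[I.] $K=\emptyset$.
\item[II.] $V(H)=S\cup T$, $|S|+|K|=\delta+o(n)$, $|K|=\Omega(n)$, and $S$ is empty or has size $\Omega(n)$. The edges of $H$ are $S$--$T$ edges of free colors and edges inside $T$ of tight colors. Each element of $S\cup K$ shares an edge of $H$ with almost all of $T$, and each vertex of $T$ with almost all of $S\cup K$.
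\item[III.] $H$ is bipartite with classes $S,T$ of size $n/2+o(n)$ and minimum degree $n/2-o(n)$, and $G[S],G[T]$ have maximum degree $o(n)$. Either $K=\emptyset$, or $|K|=n/2+o(n)$ and all colors of $H$ are tight, with $n/2-o(n)$ edges each.
\end{itemize}
In type I, and in type II with $S=\emptyset$, we ask for more. The graph $H$ is connected or has two components of order $n/2+o(n)$, and any two vertices of a component are joined by $\Omega(n^2)$ walks of length three.

A core is {\em rigid} if all its colors are tight. An edge set is {\em thin} if each vertex and each tight color lies in $o(n)$ of its edges. Deleting a thin set and $o(n)$ elements from a core leaves a core, with essentially the same constants.

\begin{lemma}\label{core}
$G$ has a core.
\end{lemma}

A {\em token} is a tuple of the same shape as the non-free elements of an edge of $H$:
\begin{itemize}
\item in type I, two vertices of one component;
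\item in type II, a pair from $S\times T$, or two vertices of $T$ in one component together with a tight color;
\item in type III, a pair from $S\times T$, together with a tight color if $K\ne\emptyset$.
\end{itemize}
So there are at most two kinds of tokens. A set is {\em balanced} if it can be partitioned into tokens. This is expressed by linear equations and parity conditions on its intersections with $S$, $T$, $K$ and the components. Hence the difference of two nested balanced sets is balanced.

\begin{lemma}\label{exc}
There are a packing $N_1,\dots,N_m$ in $G-E(H)$ with $|N_i|=o(n)$, and sets $U_i$ consisting of $\delta-|N_i|$ disjoint tokens that avoid the elements of $N_i$. Each component of $H$ has at least $C/3$ vertices outside $V(N_i)\cup U_i$.
\end{lemma}

\begin{lemma}\label{abs}
For each $\nu>0$ there is a constant $r$, depending only on $\nu$ and the constants of the core, with the following property. Let $X$ be balanced, $|X|=O(n^{1-\nu})$. If $H$ is rigid, let $\Pi$ consist of $r$ further vertices from each component, all in one class in type III. Otherwise let $\Pi=\emptyset$.

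Then there are a subgraph $A\subseteq H$ with at most $n^{1-\nu/2}$ edges and a balanced set $W$ disjoint from $X\cup\Pi$ such that, for every balanced $L\subseteq X$, some rainbow matching in $A$ has as its non-free elements exactly $W\cup L\cup\Pi$ with $|\Pi|$ vertices removed.
\end{lemma}

\subsection{Proof of Lemma \ref{core}}

Deleting $o(n)$ elements changes the other degrees by $o(n)$, so it suffices to check the degree and load conditions for almost all vertices and tight colors.

\step{Case 1.} Some set $T$ of $\lfloor n/2\rfloor$ vertices spans $o(n^2)$ edges.

Put $S=V\setminus T$. All but $o(n^2)$ of the $S$--$T$ pairs are edges, and by (\ref{min}) $S$ also spans $o(n^2)$ edges. Give the $S$--$T$ edges weight $2/n$. If all but $o(n^2)$ of them have colors of load $1-o(1)$, we get a rigid core of type III.

Otherwise, for a fixed $\eps>0$, at least $\eps n^2$ of them have colors of load at most $1-\eps$. Let $(h_{uv})$ be the indicator matrix of the remaining $S$--$T$ edges, with row averages $h_u$, column averages $h_v$ and average $h\le1-\eps$. Put
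$$x_{uv}=\frac2n\Big(1-\frac\eps4(h_{uv}-h_u-h_v+h)\Big).$$
Almost all vertex loads are still $1+o(1)$. A color that had load at most $1-\eps$ now has load at most $1-\eps/2$. Any other color has load at most $1-\frac\eps4(1+h)+\frac\eps4\cdot2h+o(1)\le1-\eta$. This is type III with $K=\emptyset$.

\step{Case 2.} Every set of $n/2-o(n)$ vertices spans $\Omega(n^2)$ edges.

We leave the condition on walks to the end. Consider the weightings of $G$ with values in $[\eta/n,(4-\eta)/n]$ and color loads at most $1-\eta$. If for a fixed $\eta$ one of them has all vertex loads equal to $1$, we have type I. Otherwise the separation theorem, applied with some $\eta=o(1)$, gives reals $z_v$ with $\sum|z_v|=n$ such that
\begin{equation}\label{dual}
\Phi(x):=\sum_v z_v(x(v)-1)\le o(n)
\end{equation}
whenever $0\le x_e\le4/n$ and the color loads are at most $1+o(1)$. Indeed, such an $x$ is brought into the required range by changing each weight by $o(1/n)$.

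Let each vertex $u$ send arcs to a set $N^+(u)$ of $\delta$ neighbors. By (\ref{min}) every edge carries an arc. For a probability vector $y$ on $V$, define $x^y$ by letting each arc from $u$ contribute $y_u$ to its edge. All color loads are then at most $1$. Let $U$ consist of the $\lceil n/2\rceil$ vertices with the largest $z_v$, and let $z_0=\min_U z=O(1)$. Writing $z(Y)=\sum_{v\in Y}z_v$, we have
\begin{equation}\label{phi}
\Phi(x^y)=\sum_u y_u\big(\delta z_u+g(u)\big)-z(U),\qquad g(u)=\sum_{v\in N^+(u)\triangle(V\setminus U)}|z_v-z_0|+O(C).
\end{equation}
For $y$ uniform on $U$ this equals the average of $g$ over $U$, up to $o(n)$. In particular it is at least $-o(n)$.

{\em First, $\sum_{v\in Y}|z_v|=o(n)$ whenever $|Y|=o(n)$.} Apply the last computation to the vector that agrees with $z$ off $Y$ and vanishes on $Y$. It gives an $x$ with $\sum_{v\notin Y}z_v(x(v)-1)\ge-o(n)$. Reset the weight of each edge meeting $Y$ to $4/n$ if it joins a vertex of $Y$ with $z_v>0$ to $V\setminus Y$, and to $0$ otherwise. Color loads and loads outside $Y$ change by $o(1)$, while $Y$ now contributes at least $(1-o(1))\sum_Y|z_v|$ to $\Phi$. So (\ref{dual}) proves the assertion. It follows that changing $o(n^2)$ weights by $O(1/n)$ changes $\Phi$ by $o(n)$.

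{\em Second, $\sum_{v\in U}(z_v-z_0)=o(n)$.} By (\ref{dual}) the average of $g$ over $U$ is $o(n)$. Hence the sum of $z_v-z_0$ over the arcs $uv$ inside $U$ is $o(n^2)$. As $U$ spans $\Omega(n^2)$ edges, $z=z_0+o(1)$ on a set $U_0\subseteq U$ of size $\Omega(n)$. If the assertion fails, then $z\ge z_0+\Omega(1)$ on a set $U_1\subseteq U$ of size $\Omega(n)$, and we may take $|U_1|=|U_0|$. Only $o(n^2)$ arcs go from $U$ to $U_1$. Move the mass of the uniform $y$ from $U_0$ to $U_1$. By (\ref{phi}), $\Phi$ becomes $\Omega(n)$, and only $o(n^2)$ weights exceed $4/n$. Setting these to zero contradicts (\ref{dual}).

We may assume that the distribution of $z_v-z_0$ converges, with mass $s\le1/2$ on the negative numbers. Let $S$ consist of the $\lfloor sn\rfloor$ vertices with the smallest $z_v$, and let $T=V\setminus S$. Then $\sum_T|z_v-z_0|=o(n)$, and for bounded $w_v\ge0$,
\begin{equation}\label{gap}
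\sum_{v\in S}w_v(z_0-z_v)=o(n)\quad\mbox{implies}\quad\sum_{v\in S}w_v=o(n).
\end{equation}
Now let $x=x^y$ with $y$ uniform on $T$. Since $\sum_v(x(v)-1)=-C$, we have
$$\Phi(x)=\sum_{v\in S}(z_0-z_v)(1-x(v))+o(n),$$
and the terms are nonnegative. So $\Phi(x)=o(n)$ is maximum up to $o(n)$, and by (\ref{gap}) all but $o(n^2)$ pairs of $T\times S$ are arcs. As $T$ spans $\Omega(n^2)$ edges, $s<1/2$. Therefore $x_e\le(4-\eta)/n$.

Removing the edges $uv$ with $z_u+z_v<0$ cannot raise $\Phi$ by $\Omega(n)$. For edges inside $T$ this gives $z_0\ge-o(1)$. If $z_0=o(1)$, then the $S$--$T$ edges give $\sum|z_v|=o(n)$, which is false. So $z_0=\Omega(1)$.

Let $t_c$ and $s_c$ be the weights of color $c$ inside $T$ and between $S$ and $T$, so $t_c+s_c\le1$. For a small constant $\theta$, multiply these weights by $1+\theta(1-t_c)$ and $1-\theta t_c$, respectively. The new weighting is allowed in (\ref{dual}), and $\Phi$ grows by
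$$2\theta z_0\sum_c t_c(1-t_c-s_c)+\theta\sum_{v\in S}(z_0-z_v)\sum_{e\ni v}x_et_{c(e)}+o(n),$$
where $c(e)$ is the color of $e$. Both sums must be $o(n)$, and (\ref{gap}) yields $\sum_c t_c(1-t_c)=o(n)$. Also $\sum_ct_c=\delta-|S|+o(n)$. So there is a set $K$ of $\delta-|S|+o(n)$ colors with $t_c=1-o(1)$. Each of them covers almost all of $T$ by edges inside $T$. Give these edges weight $2/|T|$, and give the $S$--$T$ edges of other colors weight $1/|T|$. The free colors have load at most $|S|/|T|\le1-\eta$, and we have type II.

It remains to treat walks. In the relevant cases $H$ has minimum degree $n/2-o(n)$ and contains all but $o(n^2)$ edges of $G$. Suppose that $o(n^2)$ edges join $N(u)$ to $N(v)$. If these sets shared $\Omega(n)$ vertices, a typical common vertex would have $n/2-o(n)$ neighbors outside both. Then $N(u)\cap N(v)$ would have $n/2-o(n)$ vertices and span $o(n^2)$ edges, which is impossible. So $N(u)$ and $N(v)$ are nearly complementary halves. Deleting the $o(n^2)$ edges between the halves, and $o(n)$ elements, leaves two almost complete components. \qed

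\subsection{Proof of Lemma \ref{exc}}

We begin with two ways to build packings of small matchings.

\begin{claim}\label{sparse}
Let $1\le j=o(n)$, and let $J\subseteq G$ have minimum degree at least $j$ and at least $n-\delta+j$ vertices. Then $J$ has a packing of matchings of size $j$ that covers each vertex $v$ at most $\max\{m/10,\,0.6d_J(v)\}$ times. If $E'\subseteq E(J)$ contains all edges at vertices of degree above $m/10$, we can also ensure that each matching has $O(1+|E'|/n)$ edges in $E'$.
\end{claim}

We may assume that every edge of $J$ has an end of degree $j$. The set $B$ of vertices of degree above $m/10$ is then independent, and $|B|=O(j)$. Let $B_1=\{v\in B:0.6d(v)\ge m\}$ and $B_2=B\setminus B_1$. By (G), the vertices of $B_1$ can be added to all matchings at the end. So assume $j_1=j-|B_1|\ge1$, and put $t=|V(J)|-|B_1|\ge n-\delta+j_1$. Counting degrees,
$$e(J-B)\ge j_1t/2-0.55\sum_{v\in B_2}d(v).$$
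Trim each color class of $J-B$ to at most $m$ edges. This keeps a proportion at least $\min\{1,2m/t\}$. Give each $v\in B_2$ the quota $\lfloor0.6d(v)\rfloor$. The kept edges and the quotas add up to at least $\min\{\lceil j_1t/2\rceil,j_1m\}$. This equals $j_1m$, since $t\ge2m-1$, and $t\ge2m$ if $j_1\ge2$. Discard the surplus.

Take the kept edges of $E'$ whose color occurs at most $m/10$ times in $E'$, and split them into $O(1+|E'|/n)$ groups of size at most $m/10$. Two edges {\em conflict} if they share an element or a group. Among the colors with at most $m/2$ kept edges, each edge has fewer than $m$ conflicts. By (T1) these edges form a packing with sizes differing by at most one.

Next take the colors with $s>m/2$ kept edges in turn, and assign their edges to the $s$ smallest matchings. An edge conflicts with at most $0.3m$ matchings, and a matching with at most $0.1m+o(n)$ of the edges, so Hall's theorem applies. Finally use (G) to add each $v\in B_2$ to as many of the smallest matchings as its quota says. The sizes always differ by at most one, so they end at $j_1$. Each edge of $E'$ in a matching is accounted for by a group, a vertex of $B$, or a color with more than $m/10$ edges in $E'$. This proves Claim \ref{sparse}.

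\begin{claim}\label{approx}
Let $m'=\Theta(n)$ and $\mu\to\infty$. Let $x$ be a weighting with $x_e\le1/m'$ and loads at most $1+o(1)$, and divide the edges into $O(1)$ sorts. Then the support of $x$ contains $m'$ edge-disjoint rainbow matchings, each with $(1+o(1))w+o(\mu)$ edges of every sort, where $w$ is the weight of that sort.
\end{claim}

Ignore the sorts with $w\le\sqrt\mu$, and fix $\eps>0$. Keep each edge with probability $m'x_e$, and put it at random into one of $\lceil w/(1+\eps)\rceil$ groups belonging to its sort. View a kept edge as the $4$-set formed by its elements and its group. With high probability, elements have degree at most $(1+o(1))m'$, groups have degree $(1+\eps+o(1))m'$, and codegrees are $o(n)$. By (T2) the edges split into $(1+\eps+o(1))m'$ matchings. Each group meets almost all of them, so almost all of them meet a $1-o(1)$ proportion of the groups of every sort. Letting $\eps\to0$ slowly proves Claim \ref{approx}.

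\medskip
Call the vertices outside $H$ {\em bad}. For a set $Q$ of elements, write $Q\setminus N$ for the part not used by $N$. It is enough to find a packing in $G-E(H)$ whose matchings $N$ have $o(n)$ edges, miss at most one bad vertex, and satisfy
\begin{equation}\label{need}
|N|+|Q\setminus N|\ge\delta.
\end{equation}
Here $Q=S\cup K$ in type II, and $Q$ ranges over $S$, $T$ and (if nonempty) $K$ in type III. There is no such condition in type I. Indeed, we can then choose $\delta-|N|$ disjoint tokens avoiding $N$. They leave at least $C-1$ vertices of $H$ unused, and these can be shared almost equally between the components.

For type I, (G) does all that is needed.

\step{Type II.} Put $j=\delta-|Q|=o(n)$, and give an edge $e$ the value $1-|e\cap Q|$. Then (\ref{need}) asks for total value at least $j$. If $j\ge1$, apply Claim \ref{sparse} to the graph of edges of value $1$ on $V\setminus S$. Otherwise start with empty matchings.

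Let the bad vertex $v$ have $b_v$ edges of value $1$. Each element of $Q$ lies in at most one edge at $v$, so $v$ has at most $b_v+o(n)$ edges of value $-1$, and the rest have value $0$. If $b_v<0.9m$, then $v$ has at least $1.1m-o(n)$ edges of nonnegative value, and we add it to all matchings by (G).

Form the bipartite graph that joins each of the other bad vertices to the matchings missing it. Color its edges red and blue so that at each vertex the two counts differ by at most one. If $v$ is covered $c_v\le0.6b_v$ times so far, then $c_v+(m-c_v)/2\le b_v-\Omega(n)$. So by (G) the red pairs can be realized by edges of value $1$. Then realize the blue pairs by arbitrary edges, skipping one in each matching if necessary. The total values do not decrease.

\step{Type III.} If $K\ne\emptyset$, let $K^+$ consist of $K$ and the $o(n)$ other colors with at least $1.1m$ edges between $S$ and $T$. Call an edge {\em extra} if its color is not in $K^+$, and put $k=\max\{0,\delta-|K^+|\}=o(n)$. If $K=\emptyset$, no edge is extra and $k=0$. Every vertex lies on at least $k$ extra edges.

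We shall make each $N$ cover all bad vertices, contain at least $k$ extra edges, and satisfy
\begin{equation}\label{window}
\big|\,|S\setminus N|-|T\setminus N|\,\big|\le C.
\end{equation}
After that, (G) adds the missing colors of $K^+\setminus K$ on $S$--$T$ edges, and (\ref{need}) follows.

A {\em cut} is a partition $V=S^*\cup T^*$ with $S\subseteq S^*$ and $T\subseteq T^*$. It divides the edges into {\em inner} and {\em crossing} ones. A {\em hole} is a nonadjacent crossing pair. The {\em excess} of the cut is $\max\{|S^*|,|T^*|\}-\delta$, which is at least $C/2$. A vertex of degree $\delta$ has at most as many inner edges as the excess plus its number of holes.

\step{Case 1.} Some cut of excess $\mu$ has $o(\mu n)$ holes.

Say $|T^*|=\delta+\mu$. Move to $T^*$ the $o(\mu)$ vertices of $S^*$ with fewer than $0.9\delta$ crossing edges, and update $\mu$. Let $F$ be the set of vertices of $T^*$ with fewer than $0.9\delta$ crossing edges. They are bad, and $|F|=o(\mu)$. Once the bad vertices are covered, (\ref{window}) holds if $N$ has between $\mu-C$ and $\mu$ inner edges, all in $T^*$.

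Almost all vertices of $S$ have at least $\delta+0.9\mu$ neighbors in $T^*\setminus F$, and almost all vertices of $T$ have at least $\delta-1.1\mu$ neighbors in $S^*$. Suppose $k\ge1$. Let each of the former put weight $1.8/n$ on $\lceil k+0.9\mu\rceil$ of its extra edges into $T^*\setminus F$. Let each of the latter put weight $0.8/n$ on $\max\{0,\lceil k-1.1\mu\rceil\}$ of its extra crossing edges. All weights are at most $2.6/n$ and all loads are below $1$, for colors by the choice of $K^+$. The total weight is at least $(1-o(1))(1.3k+0.37\mu)$. Claim \ref{approx} gives $\lceil1.1m\rceil$ edge-disjoint {\em auxiliary} rainbow matchings, each with at least $k+\mu/3$ edges.

Let $Y$ be the set of vertices of $T^*$ lying on more than $\gamma n$ inner or auxiliary edges. If $\gamma\to0$ slowly, then $|Y|=o(n)$ and $F\subseteq Y$. By (\ref{min}), a vertex of $T^*$ of degree above $\delta$ is nonadjacent to almost all of $S$, so there are $o(\mu)$ such vertices. The others have at most $\mu$ inner edges more than holes. Hence the set $E'$ of inner edges meeting $Y$ has size $o(\mu n)$.

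If $\mu>C$, apply Claim \ref{sparse} to $G[T^*]$ with $j=\mu-C$ and this $E'$; otherwise start with empty matchings. Cover $F$ by (G). If a matching now has more than $\mu$ inner edges, delete surplus ones that avoid $F$. Each $N_i$ has $O(\mu)$ vertices, and all but $o(\mu)$ of them are in $T^*\setminus Y$. So for each $i$, almost all auxiliary matchings have at most $\mu/3$ edges meeting $V(N_i)$.

If $k\ge1$, assign distinct auxiliary matchings with this property to the $N_i$, and add to $N_i$ those edges that share no element with it. Then $N_i$ uses at least $k$ colors outside $K^+$. Finally cover the remaining bad vertices by crossing edges, using (G).

\step{Case 2.} In every cut, the excess is $O(1/n)$ times the number of holes.

Take a cut with the fewest holes, say $\mu n$. Then $C=O(\mu)$ and $\mu=o(n)$, and by (\ref{min}) there are $O(\mu n)$ inner edges. Let $F$ be the set of vertices with at least $0.01\delta$ inner edges. They are bad, and $|F|=O(\mu)$. By the choice of the cut, each has at least $\delta/2-o(n)$ crossing edges. Put $S'=S^*\setminus F$ and $T'=T^*\setminus F$, and assume by symmetry that $\sigma_0=(|T'|-|S'|)/2\ge0$.

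Let $\sigma(e)=(|e\cap T'|-|e\cap S'|)/2$, and extend $\sigma$ linearly to matchings and weightings. Call $e$ {\em positive} or {\em negative} according to the sign of $\sigma(e)$. Once the bad vertices are covered, (\ref{window}) says that $\sigma(N)$ lies in
$$I=[\sigma_0-C/2,\ \sigma_0+C/2].$$

{\em A fractional solution.} Let each $u\in T'$ select all its edges into $T'\cup F$, and at most $k$ edges into $S'$, so that it selects at least $k$ extra edges. Each selection contributes weight $1/|T'|$. A vertex $v\in F$ now has some load $\phi_v$ with $\Omega(1)\le\phi_v\le1$. Scale its edges up to load $\psi_v=\min\{1,1.5\phi_v\}$, and spread $1-\psi_v$ evenly over its edges into $S'$. Call the result $x^T$.

The weights of $x^T$ are at most $(1+o(1))/m$ inside $T'$, zero inside $S'$, and at most $0.8/m$ elsewhere. Its loads are at most $1+o(1)$, and at most $0.03$ on $T'$. Let $\omega|T'|$ be the number of nonadjacent $S'$--$T'$ pairs. On average a vertex of $T'$ has at least $\delta-|S'|+\omega$ neighbors in $T'\cup F$. Since $\min I=\delta-|S'|-|F|/2$, we get
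$$\sigma(x^T)\ge\min I+\omega+\sum_{v\in F}(\psi_v-\phi_v).$$
The cut $(S'\cup F,T')$ has $|T'|\big(\omega+\sum_F(1-\phi_v)\big)\ge\mu n$ holes, and $\psi_v-\phi_v=\Omega(1-\phi_v)$. Hence $\sigma(x^T)\ge\min I+\Omega(\mu)$. The symmetric construction gives $x^S$ with $\sigma(x^S)\le\max I-\Omega(\mu)$.

In both weightings the edges with $\sigma\ne0$ have weight $O(\mu)$. So there is $\lambda\in[\eta,1-\eta]$ such that $x=\lambda x^T+(1-\lambda)x^S$ has $\sigma(x)\in I$. Now $x_e\le(1-\eta)/m$, the vertices of $F$ have load $1$, the other vertices have load at most $1-\eta$, and the extra edges have weight at least $k$.

{\em Securing the extra edges.} Let $Z_\theta$ be the set of elements at which the extra edges have weight at least $1-\theta$. Suppose $\theta$ is small and $q\in Z_\theta$. Then $q$ lies on $m+\Omega(n)$ extra edges, and these have weight $1-O(\theta)-o(1)$ in each of $x^T$ and $x^S$. If $q$ is a vertex, then $q\in F$. If $q$ is a color, its $S'$--$T'$ edges have weight at most $0.55+o(1)$ in either weighting. In both cases $q$ lies on $\Omega(n)$ positive and $\Omega(n)$ negative extra edges. Thus $|Z_\theta|=O(\mu)$. One of two alternatives holds.

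(i) $k\le|Z_\theta|+o(\mu)$ for some $\theta=o(1)$. Put $Z=Z_\theta$. If $j=k-|Z|\ge1$, apply Claim \ref{sparse} to the extra edges avoiding $Z$, and call the edges of the resulting packing {\em fixed}.

(ii) $k\ge|Z_\theta|+\theta\mu$ for a small constant $\theta$. The extra edges avoiding $Z_\theta$ then have weight $\Omega(k+\mu)$. Multiply their weights by $1+\theta'$, where $\theta'\ll\theta$, and restore the loads on $F$ by scaling down non-extra edges. This moves $\sigma(x)$ by $O(\theta'\mu)$, so mixing in an $O(\theta')$ share of $x^T$ or $x^S$ returns it to $I$. The extra edges now have weight $k+\Omega(k+\mu)$, and the bounds on weights and loads persist. Put $Z=\emptyset$; there are no fixed edges.

{\em Rounding.} Take small constants $\xi\ll\eps$, and replace $x$ by $(1-\xi)x+\xi x^T$. Put each edge into a {\em reserve} with probability $\eps$. Give the reserve weight zero, and divide the other weights by $1-\eps$. Also give weight zero to the fixed edges, to the edges with two elements in $F\cup Z$, and to the non-extra edges meeting $Z$. These three sets have total weight $o(\mu)$.

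Apply Claim \ref{approx} with $m'=m$. Sort the edges by $\sigma$, by being extra, and by whether they meet $F$ or have a color in $Z$. Each matching misses $o(\mu)$ elements of $F\cup Z$. Insert its fixed edges, deleting the edges that share an element with them. Then use (G) to add the missing elements of $F\cup Z$, one per edge, using extra edges for those of $Z$. This changes $o(\mu)$ edges in each matching. Now every $N_i$ has at least $k$ extra edges, at least $k+\Omega(\mu)$ in alternative (ii), and
$$\min I\le\sigma(N_i)\le\max I+O(\xi\mu).$$

Suppose $\sigma(N_i)>\max I$. Then $N_i$ has $\Omega(\mu)$ positive edges. This is immediate if $C=\Omega(\mu)$, as $\sigma_0\ge0$. Otherwise $\sigma(x^T)=\Omega(\mu)$, so the positive edges have weight $\Omega(\mu)$ in $x$. Take positive non-fixed edges of $N_i$ one at a time. If the edge contains some $q\in F\cup Z$, replace it by a negative reserve edge whose only element in $F\cup Z$ is $q$, and which is extra if $q\in Z$. Otherwise delete it.

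Each step lowers $\sigma(N_i)$ by between $1/2$ and $2$, so it reaches $I$ in $O(\xi\mu)$ steps. Over all $i$, only $O(\xi\mu/\eps)$ elements $q$ run short of reserve edges, and we can skip those. At least $k$ extra edges remain: in (i) because $Z$ and the fixed edges are kept, and in (ii) because $\xi$ is small. Finally cover the other bad vertices by $S'$--$T'$ edges, using (G).

In both cases every edge used is inner, contains a bad vertex, or has a color outside $K\neq\emptyset$. So none of them lies in $H$. \qed

\subsection{Proof of Lemma \ref{abs}}

Our gadgets are unions of paths. A gadget is {\em on} if we use the first, third, \dots\ edges of each path, and {\em off} if we use the others.

\step{Switches.} Suppose $H$ is not rigid. A {\em switch} for a token $(u,v)$ is a rainbow path of length three from $u$ to $v$ in free colors. A switch for a token $(u,v,c)$ is a rainbow path $u\,s\,u'v's'v$ with $s,s'\in S$ and $u'v'$ of color $c$. Turning a switch on adds exactly its token to the non-free elements covered. By the definition of a core, every token has a switch avoiding any $o(n)$ other elements.

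\step{Links.} Suppose $H$ is rigid, and fix a component. In type III let $V_1,V_2$ be the two classes, with $\Pi\subseteq V_2$. Otherwise let $V_1=V_2$ be the component. A {\em state} is an ordered triple of distinct vertices of $V_2$. Let $\tau=(u,v,a_0)$ be a token with $u\in V_1$ and $v\in V_2$. A {\em link} from $p=(y_0,y_1,y_2)$ over $\tau$ to $p'=(y'_0,y'_1,y'_2)$ consists of four disjoint paths with the following colors:
\begin{align*}
&P \mbox{ from $u$ to $v$:} && a_1,a_2,\dots,a_{11};\\
&P_j \mbox{ from $y_j$ to $y'_j$:} && b_j,\ a_{4j+3},\ a_{4j+2},\ a_{4j+1},\ a_{4j},\ b_{j+1}\qquad(j=0,1,2).
\end{align*}
The indices of $b_j$ and $P_j$ are taken modulo $3$, and the fifteen colors are distinct. Besides $p,\tau,p'$, a link has $39$ {\em inner} elements. When on, it is a rainbow matching covering exactly the inner elements, $p$ and $\tau$. When off, it is a rainbow matching covering exactly the inner elements and $p'$.

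\begin{claim}\label{links}
Prescribe two of $p,\tau,p'$, disjoint from each other. Then there are $O(n^{13})$ links, and $O(n^{12})$ of them contain any given further element. If $p$ is prescribed, there are $\Omega(n^{13})$ links.
\end{claim}

First count systems of four walks with this pattern of colors. Following a fixed tight color is an injective map defined on almost all vertices, and any vertex meets almost all tight colors. Given $p$ and $\tau$, there are $\Theta(n^{10})$ walks $P$. For each, all but $o(n^3)$ choices of $b_0,b_1,b_2$ give walks $P_j$. Given $p$ and $p'$, there are $\Theta(n^3)$ choices of the $b_j$, then $\Theta(n^3)$ choices for the four middle edges of each $P_j$, and then almost every $u$ gives a walk $P$. The case of $\tau$ and $p'$ is the first case with the $P_j$ read backwards.

It remains to show that only $O(n^{12})$ systems have an unprescribed element equal to a given element or to another element of the system. In each case we describe the system by thirteen parameters, one of which is determined by the other twelve and the coincidence.

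Given $p$ and $\tau$, use the $b_j$ together with the inner vertices of $P$, or with any ten of $a_1,\dots,a_{11}$. This handles the colors and the vertices of $P$. A vertex of $P_j$ other than $y_j$ depends injectively on $b_j$, on which $P$ and $P_{j+1}$ do not depend. The vertex $y'_j$ depends injectively on $b_{j+1}$, on which the rest of $P_j$ does not depend. If two inner vertices of $P_j$ coincide, then any one color on the closed walk between them is determined by the other parameters.

Given $p$ and $p'$, use $u$ and the $b_j$, together with the three central vertices of each $P_j$, or with any three of its four middle colors. This handles the colors and the vertices of the $P_j$. A vertex of $P$ depends injectively on $u$, on which the $P_j$ do not depend. For two equal vertices of $P$, use $u,a_1,\dots,a_{11},b_0$. These determine $P_2$ (backwards), $P_1$ and $a_0$ in turn, and the closed walk in $P$ determines one of them. This proves Claim \ref{links}.

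\medskip
A {\em chain} is a sequence of links, each starting at the state where the previous one ends, and otherwise disjoint. A {\em ring} is a chain closed up so that it ends at its initial state. We turn all its links on or off together. Turning a ring on adds exactly its tokens to the elements covered. Turning a chain on adds its tokens and its first state, and removes its last state.

\begin{claim}\label{acc}
For each fixed $0<\eps\le1/500$ there is a constant $h$ with the following property. Suppose we are given at most $n^{2\eps}$ {\em requests}, each a nonempty set of at most $\log n$ disjoint tokens. Then there are disjoint new tokens, called {\em digits}, forming $h$ blocks of size $\lfloor\eps\log n\rfloor$, and at most $n^{4\eps}$ rings, such that:
\begin{itemize}
\item each ring passes over one request and $O(\log n)$ digits, and the rings are disjoint outside their tokens;
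\item for any $h+1$ requests we can choose one ring over each, no two sharing a digit.
\end{itemize}
The new elements can be chosen outside any set of $o(n)$ elements.
\end{claim}

Put $\rho=n^{-4\eps}/2$. Distribute the available elements independently at random into a class $R_0$, with probability $1/2$, and $\lfloor n^{4\eps}\rfloor$ further classes $R$, with probability $\rho$ each. Each request receives $\lfloor n^{2\eps}\rfloor$ classes $R$ of its own. Let $\mathcal P$ be the set of states in $R$, and put $\Delta=\rho^{42}n^{13}$.

By Claim \ref{links}, one element affects each of the counts below by $O(n^{12})$. So by McDiarmid's inequality they all deviate from their means by at most $n^{12.6}=o(\Delta)$. We may therefore assume that $R_0$ has $\Theta(n^3)$ tokens, that $|\mathcal P|=\Theta(\rho^3n^3)$, and that for each $R$ the links with inner elements in $R$ satisfy:
\begin{itemize}
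\item[(a)] for disjoint $p,\tau$, there are $\Omega(\Delta)$ links from $p$ over $\tau$ to $\mathcal P$;
\item[(b)] for all $\tau,p'$, there are $O(\Delta)$ links from $\mathcal P$ over $\tau$ to $p'$;
\item[(c)] for disjoint $p,p'$, there are $\Theta(\rho^{-3}\Delta)$ links from $p$ to $p'$ over tokens in $R_0$.
\end{itemize}
Avoiding $O(\log n)$ further elements changes these counts by $o(\Delta)$.

Put $d=h\lfloor\eps\log n\rfloor$ and $t=\lfloor7\log n/\log h\rfloor$. Choose $d$ digits independently and uniformly among the tokens in $R_0$. With high probability they are disjoint, so we ignore overlaps between them. We show that for a constant $\gamma>0$ independent of $h$, and large $h$, the following holds with high probability.
\begin{itemize}
\item[$(*)$] For every request, every class $R$ of it, and every set $Y$ of at most $\gamma d$ digits, there is a ring over the request and at most $t$ digits outside $Y$, whose other elements lie in $R$.
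\end{itemize}

Fix the request, $R$ and the positions of $Y$. By (a), build a chain over the request from some $p_0\in\mathcal P$. We expose the digits outside $Y$ one at a time, in phases. At the start of a phase we have a set $\mathcal S\subseteq\mathcal P$, and one chain from $p_0$ to each state in it; initially $|\mathcal S|=1$. During the phase we collect a set $\mathcal S'$ of states reached by extending these chains over one new digit.

Let $c$ be a small constant, and suppose $|\mathcal S'|\le c|\mathcal P|$. By (c) there are $O(c|\mathcal S|n^3\Delta)$ links from $\mathcal S$ to $\mathcal S'$ over tokens in $R_0$. So with probability at least $1/2$, only $O(c|\mathcal S|\Delta)$ of them pass over the next digit. By (a), this digit gives $\Omega(|\mathcal S|\Delta)$ extensions of our chains in all. By (b), it then adds $\Omega(|\mathcal S|)$ new states to $\mathcal S'$. Call such a digit {\em useful}.

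The phase ends when $|\mathcal S'|\ge\min\{\sqrt h\,|\mathcal S|,\,c|\mathcal P|\}$. This takes $O(\sqrt h)$ useful digits, and we then replace $\mathcal S$ by $\mathcal S'$. After fewer than $t$ phases we have $|\mathcal S|\ge c|\mathcal P|$. By (c) there are now $\Omega(n^3\Delta)$ links over tokens in $R_0$ that close one of our chains into a ring. By (b) they pass over $\Omega(n^3)$ different tokens. At this stage a digit is useful if it is one of these.

So each digit is useful with conditional probability at least some constant $c'>0$ independent of $h$. We need $O(t\sqrt h)$ useful digits, which is less than $c'd/4$ for large $h$. As $\gamma\le1/2$, the probability of failure is at most $e^{-c'd/16}$. For small $\gamma$ there are at most $e^{c'd/32}$ choices of $Y$, and there are fewer than $n$ classes. For large $h$ the union bound proves $(*)$.

Put $\ell=\lceil9/\eps\rceil$. Take $h$ so large that also $\ell ht\le\gamma d$, and the number of sets of at most $t$ digits is at most $(ed/t)^t\le n^8$. For a given request we pick one ring from each of its classes in turn. Let $\mathcal Y$ be the family of sets of at most $ht$ digits that meet every ring picked so far.

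If $\mathcal Y\ne\emptyset$, some ring with at most $t$ digits in the next class avoids an $n^{-\eps}$ proportion of $\mathcal Y$. Otherwise the union of $\ell$ independent random members of $\mathcal Y$ avoids a given ring with probability less than $n^{-9}$. Then some such union meets the digit sets of all these rings, contrary to $(*)$. We pick such a ring. Since $|\mathcal Y|\le2^d=n^{O(1)}$ at the start, $\mathcal Y$ is empty before the classes run out.

Thus each request has a ring avoiding any $ht$ digits, and rings for $h+1$ requests can be chosen greedily. This proves Claim \ref{acc}.

\step{The absorber.} For each kind of token, take a superconcentrator (T4) whose inputs are the elements of $X$. Give each of its internal vertices $w$ a new token $\tau_w$ of this kind. An input {\em offers} itself, and an internal vertex offers the elements of its token. The {\em register} of a non-input vertex is the set of tokens of this kind formed from elements offered by it and its in-neighbors. There are $O(|X|)$ registers, each of bounded size.

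Split a balanced $L\subseteq X$ into tokens, and suppose that $s$ of them have a given kind. For each coordinate, join the $s$ elements occupying it to the first $s$ outputs by disjoint paths. A vertex on one of these paths takes this coordinate from its predecessor. Any other internal vertex takes it from its own token. In this way we choose at most one token from each register, and the chosen tokens partition $L\cup\bigcup_w\tau_w$.

If $H$ is not rigid, let $A$ consist of one switch for each token of each register, disjoint outside their tokens. Let $W$ consist of the $\tau_w$ and the vertices covered when all switches are off. Turning on the switches of the chosen tokens gives the required matching.

If $H$ is rigid, put $\eps=\min\{\nu/10,1/500\}$ and $r=3h$. For each component, go through its registers in order and apply Claim \ref{acc} with new elements each time. The requests are the single tokens of the current register and the nonempty subsets of the blocks from the previous step. At the end, split the part of $\Pi$ in this component into $h$ states, one for each of the last blocks. For every nonempty subset of such a block, build a chain over it from the state of the block. By Claim \ref{links} these chains can use new elements apart from their tokens and first states.

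Let $A$ be the union of all rings and chains. It has $O(n^{1-\nu+4\eps}\log n)\le n^{1-\nu/2}$ edges. Let $W$ consist of the $\tau_w$, all digits, and the elements covered when everything is off.

Given $L$, go through the registers again. At each step we must cover the chosen token, if any, and the still uncovered digits of the previous $h$ blocks. These are at most $h+1$ requests, and we turn on rings over them that share no digit. At the end, turn on the chain over the uncovered digits of each last block, if it has any. Everything in $W\cup L\cup\Pi$ is now covered exactly once, except for one state for each last block. \qed

\subsection{Proof of Theorem \ref{main}}

Take $H$, $N_i$ and $U_i$ from Lemmas \ref{core} and \ref{exc}. Each $U_i$ contains almost all of $V(H)\cup K$. Put $\nu=\alpha/2$, with $\alpha$ from (T3). Let $H_0$ contain each edge of $H$ independently with a probability that tends to zero sufficiently slowly. Then $H_0$ is thin.

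\step{Absorbers.} We build edge-disjoint absorbers $A_1,\dots,A_m$ in turn. At step $i$, call an element {\em busy} if it lies in more than $n^{1-\nu/4}$ edges of the earlier absorbers. There are $O(n^{1-\nu/4})$ busy elements.

If $H$ is rigid, we need a set $\Pi_i$ as in Lemma \ref{abs}, consisting of non-busy vertices outside $V(N_i)\cup U_i$. Since $C\to\infty$, Lemma \ref{exc} leaves enough unused vertices. If they are busy, we exchange them for vertices of $U_i$ in the same class and component. If $H$ is not rigid, put $\Pi_i=\emptyset$.

Split $U_i$ into tokens, and put each token without busy elements into $X_i$ with probability $n^{-\nu}$. Put each free color not used by $N_i$ into a set $\Gamma_i$ with the same probability. By Chernoff's bound we may assume that $|X_i|=O(n^{1-\nu})$, that the edges with colors in $\Gamma_i$ form a thin set, and that
\begin{equation}\label{res}
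\begin{array}{c}\mbox{each $q\in U_i\setminus X_i$ lies in at least $n^{1-3\nu}$ edges of $H_0$}\\ \mbox{whose other two elements are in $X_i\cup\Gamma_i$.}\end{array}
\end{equation}
Delete from $H$ the edges of $H_0$ and of the earlier absorbers, the busy elements, the non-free elements outside $U_i\cup\Pi_i$, and the colors of $\Gamma_i$ and $N_i$. What remains is a core. Lemma \ref{abs} gives $A_i$ and $W_i$ in it, for $X_i$ and $\Pi_i$. Since busy elements are avoided, $A_1\cup\dots\cup A_m$ is thin.

\step{Exact loads.} Put $U'_i=U_i\setminus(X_i\cup W_i)$, a balanced set. Let $H_i$ consist of the edges of $H$ outside $H_0$ and all absorbers whose non-free elements lie in $U'_i$, and whose colors are not in $\Gamma_i$ and are not free colors of $N_i$ or $A_i$. This is again a core.

\begin{claim}\label{frac}
$H_i$ has a weighting $x^i$ with $0\le x^i_e\le1/m$, all loads at most $1$, and loads at least $1-1/n$ on $U'_i$.
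\end{claim}

Multiply the core weighting by $1-\gamma$, where $\gamma\to0$ slowly. Each $q\in U'_i$ then has load $1-d_q$ with $d_q=(1+o(1))\gamma$. The numbers $d_q$ satisfy the linear equations for balanced sets, because $U'_i$ and the edges do. Put $D=n/\sqrt\gamma$. We can choose a multiset of tokens in which each $q$ occurs between $Dd_q-O(1)$ and $Dd_q-1$ times.

Take a switch for each token in turn. In the rigid case, take instead a link that starts where the previous link in that component ended, and ends at a state disjoint from the next token. We make all these gadgets edge-disjoint. To do so, we avoid, outside the prescribed token and state, every element already used in more than $\gamma^{1/4}n$ gadgets. There are $O(\sqrt\gamma\,n^2)$ gadgets, so $o(n)$ elements are avoided and the used edges form a thin set. Hence the next gadget always exists.

Add $1/D=o(1/n)$ to the edges that are used when a gadget is on, and subtract it from the other edges of the gadget. Each token gains $1/D$ at its elements. The contributions of the states cancel, except for the first and last state in each component. Free colors change their loads by $o(1)$. The weights were in $[\eta/n,(4-\eta)/n]$, so they stay in $[0,1/m]$. This proves Claim \ref{frac}.

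\step{Completion.} For an index $i$ and an edge $e=uv$ of color $c$, form the $4$-set
$$\{(i,u),(i,v),(i,c),e\}.$$
Let $\mathcal G_1$ contain $\lfloor n^2x^i_e\rfloor$ copies of it for each $e\in H_i$. Let $\mathcal G_2$ contain $n$ copies of it for each edge $e$ as in (\ref{res}) with $q\in U'_i$. The two hypergraphs share exactly the vertices $(i,q)$ with $q\in U'_i$. All degrees in either one are at most $n^2$, and all codegrees are $O(n)$. The shared vertices have degree at least $n^2-2n$ in $\mathcal G_1$ and at least $n^{2-3\nu}$ in $\mathcal G_2$. So (T3) applies with $D=n^2$.

It gives edge-disjoint rainbow matchings $M_i$, where $M_i$ covers $U'_i$ and its other non-free elements lie in $X_i$. The part $L_i$ of $X_i$ missed by $M_i$ is balanced. Let $M'_i\subseteq A_i$ be the matching that Lemma \ref{abs} gives for $L_i$. Then $N_i\cup M_i\cup M'_i$ is a rainbow matching. It covers as many vertices as $V(N_i)\cup U_i$ contains, namely $2\delta$. These $m$ matchings are edge-disjoint, so $G$ is not a counterexample. \qed

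\end{document}
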